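\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\CP}[1]{\mathbb{C}P^{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}

\title{The classification of simply connected cohomogeneity one\\ manifolds with Spin(7) holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
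\maketitle

\begin{abstract}
We classify the complete simply connected manifolds with holonomy Spin(7) on which a compact Lie group acts with cohomogeneity one. No diagonal ansatz, additional symmetry or asymptotic behaviour is assumed. All such manifolds turn out to be asymptotically conical (AC) or asymptotically locally conical (ALC). For every Aloff--Wallach space we also show that the passage from ALC to incomplete metrics happens at a single parameter, and that each of its invariant Spin(7)-cones has a conically singular ALC deformation.
\end{abstract}

\tableofcontents

\section{Introduction}

The first complete metric with holonomy Spin(7), due to Bryant--Salamon \cite{BS}, lives on the spinor bundle $\mathbf{S}_+(S^4)$. It is asymptotically conical (AC) and has cohomogeneity one. Cveti\v{c}--Gibbons--L\"u--Pope \cite{CGLP1,CGLP2} discovered asymptotically locally conical (ALC) examples, whose ends are circle bundles with fibres of bounded length over $\mathrm{G}_2$-cones. These are the $\mathbb{A}_8$ metric on $\R^8$, the $\mathbb{B}_8$ family on $\mathbf{S}_+(S^4)$ and, numerically, the $\mathbb{C}_8$ family on the canonical bundle $K_{\CP3}$. Bazaikin \cite{Baz07,Baz08} studied the last two rigorously and obtained an analogue of the $\mathbb{C}_8$ family on the canonical bundle of the flag manifold $F_3=\SU(3)/T^2$.

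Further examples have an Aloff--Wallach space $N(k,l)$ as principal orbit. Reidegeld \cite{Rei11} constructed diagonal solutions near the singular orbits. For $N(1,-1)$ and the symmetry group $\SU(3)\times\U(1)$, Lehmann \cite{Leh} decided which of them are complete. He found two 1-parameter families, each passing from ALC metrics through one AC metric to incomplete ones. Chi constructed ALC families for the other Aloff--Wallach spaces \cite{Chi22} and later showed that each family contains an interval of ALC metrics with an AC endpoint \cite[Theorem 1.1]{Chi25}. That theorem makes no assertion beyond the endpoint.

These results do not say whether there are other complete examples. The main difficulty is $N(1,1)$, where the invariant coclosed $\mathrm{G}_2$-structures form a 10-dimensional space. The works \cite{KY,Rei11,BM} treat a diagonal part of it, of dimension five. We prove that there are no other simply connected examples.

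To state the results, let $n=(n_1,n_2,n_3)$ be a triple of coprime integers with sum zero. Put
\[
\U(1)_n=\{\diag(z^{n_1},z^{n_2},z^{n_3})\},\qquad N_n=\SU(3)/\U(1)_n=N(n_1,n_2).
\]
Suppose $n_1\le0$ and $n_2\le n_3$. If $n_1<0$, then $N_n$ is the principal orbit of a $\mathbb{C}^2/\Z_{|n_1|}$-bundle $M_n$ over $\CP2$. If $n_1=0$, it is the principal orbit of an $\R^3$-bundle $M_n=M_{S^5}$ over $S^5$. For $n=(-1,-k,k+1)$ the space $M_n$ is the manifold $\mathcal{Q}\otimes\mathcal{O}(k)$, where $\mathcal{Q}$ is the universal quotient bundle of $\CP2$. For $k=1$ this is diffeomorphic to $T^*\CP2$. The structures $\Psi_\mu$ on $M_n$ are described in Theorem \ref{thmB}.

\begin{thmx}\label{thmA}
Let $(M,g)$ be a complete simply connected manifold with holonomy Spin(7), on which a compact Lie group acts isometrically with cohomogeneity one. Up to scale, $(M,g)$ is isometric to one of the following:
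\begin{enumerate}
\item $\R^8$ with the $\mathbb{A}_8$ metric;
\item $\mathbf{S}_+(S^4)$ with the Bryant--Salamon metric or an ALC member of the $\mathbb{B}_8$ family;
\item $K_{\CP3}$ or $K_{F_3}$ with an ALC member of Bazaikin's 1-parameter family;
\item $M_{S^5}$ with $\Psi_\mu$, where $\mu\ge\mu_\ac$;
\item $\mathcal{Q}\otimes\mathcal{O}(k)$, $k\ge0$, with $\Psi_\mu$, where $\mu\ge\mu_\ac$ if $k\ne1$ and $\mu>\mu_\ac$ if $k=1$.
\end{enumerate}
Conversely, all these metrics are complete and have holonomy Spin(7).
\end{thmx}

In particular $(M,g)$ is ALC or AC. Up to scale there is exactly one AC example on each of $\mathbf{S}_+(S^4)$, $M_{S^5}$ and $\mathcal{Q}\otimes\mathcal{O}(k)$, $k\neq1$, and there are no others. The families in the list come from the works cited above. What is new is that the list, with these parameter ranges, is exhaustive.

By passing to the universal cover, Theorem \ref{thmA} applies whenever $\pi_1(M)$ is finite, and so to every action of a compact semisimple group. We do not settle the case where the group has a torus factor and $\pi_1(M)$ is infinite. For comparison, Cleyton--Swann \cite{CS} classified cohomogeneity one $\mathrm{G}_2$-manifolds with a simple symmetry group.

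The next two results extend Theorems A, B and C of \cite{Leh} to all Aloff--Wallach spaces. The factor $\U(1)=T^2/\U(1)_n$ acts by right translations.

\begin{thmx}\label{thmB}
Up to scale and discrete symmetries, the $\SU(3)\times\U(1)$-invariant torsion-free Spin(7)-structures near the singular orbit of $M_n$ form a family $\Psi_\mu$, with $\mu\in\R$ if $n_1<0$ and $\mu>0$ if $n_1=0$. There is a parameter $\mu_\ac$ such that
\begin{itemize}
\item $\Psi_\mu$ is complete and ALC if $\mu>\mu_\ac$,
\item $\Psi_\mu$ is complete and AC if $\mu=\mu_\ac$,
\item $\Psi_\mu$ is incomplete if $\mu<\mu_\ac$.
\end{itemize}
If the $n_i$ are pairwise distinct, then $\SU(3)$-invariance implies $\U(1)$-invariance.
\end{thmx}

\begin{thmx}\label{thmC}
Let $C$ be an $\SU(3)\times\U(1)$-invariant Spin(7)-cone over an Aloff--Wallach space. Apart from $C$, there are up to scale exactly two invariant torsion-free Spin(7)-structures that are asymptotic to $C$ at its vertex. One is forward complete and ALC. The other is forward incomplete.
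\end{thmx}

\subsection*{Strategy of the proofs}

Theorems \ref{thmB} and \ref{thmC} use the projective coordinates and the comparison argument of \cite{Leh}. We observe that the comparison works for every $n$ if one divides by the metric coefficient belonging to the largest $n_i$, and that the resulting system is a gradient flow.

For Theorem \ref{thmA} we first reduce to the groups $\SU(3)$ and $\Sp(2)$. We then write the full system on $N(1,1)$ as an equation for a symmetric $3\times3$ matrix, a vector and a scalar. It contains the system on $S^7$. A first integral shows that every solution which closes smoothly has a reflection symmetry. The reflection yields two functions $y,z$ which satisfy a linear system with non-negative coefficients and whose vanishing forces the holonomy into $\SU(4)$.

The remaining step uses that a complete Ricci-flat metric of cohomogeneity one has polynomially bounded coefficients. For a solution outside our list, this bound rules out collapse at infinity. The solution then converges to a cone, which contradicts the growth of $y$ and $z$. The passage from volume growth to conical convergence is in the spirit of B\"ohm \cite{Boehm}. For diagonal metrics with singular orbit $S^4$, $\CP3$ or $F_3$, our conclusions overlap with \cite{Baz08,BM}.

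\section{Preliminaries}

\subsection{Cohomogeneity one Spin(7)-manifolds}

Let a compact connected group $G$ act with cohomogeneity one and preserve a Spin(7)-structure $\Psi$. On the union $I\times G/H$ of the principal orbits we have $g=dt^2+g_t$ and $\Psi=dt\wedge\varphi+\psi$. Here $\varphi$ is a family of invariant $\mathrm{G}_2$-structures and $\psi=*\varphi$. The structure is torsion-free if and only if \cite{Hit}
\begin{equation}\label{flow}
d\psi=0,\qquad \dot\psi=d\varphi .
\end{equation}

Suppose that $M$ is complete, simply connected and has holonomy Spin(7). Every parallel 4-form is then a multiple of $\Psi$, so connected groups of isometries preserve $\Psi$. By the theorems of Bochner and Cheeger--Gromoll, $M$ is non-compact with one end. Hence $M=G\times_KW$, where $K$ acts transitively on the unit sphere $K/H$ of $W$. Since $G/K$ is simply connected, $K$ is connected and $\dim W\ge2$. Let $t$ be the distance from $G/K$. Smoothness implies that, as $t\to0$,
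\begin{equation}\label{smooth}
\psi_t\to\text{the pull-back of }\Psi|_{G/K},\qquad g_t=(1+o(1))\,(g_{G/K}+t^2g_{K/H}).
\end{equation}
The second statement compares quadratic forms. It uses a $K$-invariant complement of $\mathfrak{k}$ in $\mathfrak{g}$ and the unit round metric $g_{K/H}$.

For an invariant vector field $X$ tangent to the orbits, $\omega_X=dt\wedge X^\flat+X\lrcorner\varphi$ is a section of $\Lambda^2_7$. Every invariant section has this form.

\begin{lemma}\label{hol}
Let $G=\SU(3)$ or $\Sp(2)$, and let $(M,\Psi)$ be complete, simply connected, torsion-free and not flat. Its holonomy is a proper subgroup of Spin(7) if and only if $\omega_X$ is closed for some invariant unit vector field $X$ on $I\times G/H$.
\end{lemma}

\begin{proof}
If $\omega_X$ is closed, it is also coclosed, because $*\omega_X$ is a multiple of $\omega_X\wedge\Psi$. The curvature term in the Weitzenb\"ock formula vanishes on $\Lambda^2_7$, and $|\omega_X|$ is constant. So $\omega_X$ is parallel. The metric is analytic, so the holonomy is reduced.

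Conversely, $M$ has no Euclidean de Rham factor, since the other factor would be homogeneous and hence flat. A proper holonomy group is therefore $\SU(4)$, $\Sp(2)$ or $\SU(2)^2$. The parallel sections of $\Lambda^2_7$ then form a space of dimension 1, 2 or 3, on which $G$ must act trivially.
\end{proof}

\subsection{Asymptotic geometries}

We use the terms AC and ALC as in \cite[Section 2.3]{Leh}: the structure converges to its model at a polynomial rate, with all derivatives. A solution of \eqref{flow} is \emph{forward complete} if it exists for all large $t$. Let $L$ be the shape operator of the orbits and $V$ their volume density, so that $\dot V/V=\tr L$.

\begin{lemma}\label{growth}
Along a forward complete solution, $V/t^7$ has a finite limit. Moreover, $g_t$ and $g_t^{-1}$ are $O(t^N)$ for some $N$.
\end{lemma}

\begin{proof}
Ricci-flatness gives $\frac{d}{dt}\tr L=-|L|^2\le-\frac17(\tr L)^2$. Thus $V^{1/7}$ is positive and concave, which gives the limit and $0\le\tr L\le C/t$. By Cauchy--Schwarz,
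\[
\int_t^{2t}|L|\le\big(t\tr L(t)\big)^{1/2}\le C .
\]
So $g_t$ and $g_{2t}$ are uniformly equivalent.
\end{proof}

Let $\mathcal{S}$ be the space of invariant coclosed $\mathrm{G}_2$-structures on $G/H$ with a given orientation. Let $\mathcal{C}\subset\mathcal{S}$ be the set of links of Spin(7)-cones, defined by $d\varphi=4\psi$.

\begin{lemma}\label{conv}
Assume that $\mathcal{C}$ is compact. Let $\psi_t$ be forward complete, and suppose that $t_j^{-4}\psi_{t_j}$ stays in a compact subset of $\mathcal{S}$ for some sequence $t_j\to\infty$. Then $t^{-4}\psi_t$ approaches $\mathcal{C}$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Along a subsequence, the solutions $t\mapsto t_j^{-4}\psi_{t_jt}$ converge near $t=1$. By Lemma \ref{growth} the limit has $V=ct^7$. Equality then holds in $|L|^2\ge\frac17(\tr L)^2$, so $L=\mathrm{Id}/t$ and $\dot\psi=4\psi/t$. Hence every accumulation point of $t^{-4}\psi_t$ in $\mathcal{S}$ lies in $\mathcal{C}$. The curve $t^{-4}\psi_t$ therefore enters any compact neighbourhood of $\mathcal{C}$ at arbitrarily large times, and eventually stops meeting its boundary.
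\end{proof}

\subsection{The possible principal orbits}

We need one fact from linear algebra. The stabiliser in Spin(7) of an oriented 2-plane is $\U(3)$. It acts on the orthogonal complement $\mathbb{C}^3$ in the standard way and on the plane by $\det^{-1}$. The restriction of $\Psi$ to $\mathbb{C}^3$ is $\frac12\omega^2$, where $\omega$ is the Hermitian form.

\begin{proposition}\label{reduction}
In Theorem \ref{thmA} we may assume that either $G=\SU(3)$ and $G/H^0=N_n$, or $G=\Sp(2)$ and $G/H^0=\Sp(2)/\Sp(1)=S^7$.
\end{proposition}

\begin{proof}
We may take $G$ to act almost effectively and to be the product of a simply connected semisimple group $G'$ and a torus. As $G/K$ is simply connected, $G'$ acts transitively on it, with connected isotropy group $K'$.

Suppose that $G'$ is not transitive on $G/H$. Then $G/H$ fibres over a torus and has infinite fundamental group. Hence $\dim W=2$, and $K'$ acts trivially on $W$. Choose $Y\in\mathfrak{k}$ acting non-trivially on $W$, with $\mathfrak{g}'$-component $Y'$ orthogonal to $\mathfrak{k}'$. Then $Y'$ normalises, and hence centralises, $\mathfrak{k}'$. The element $Y$ acts on $\mathfrak{g}'/\mathfrak{k}'\cong\mathbb{C}^3$ by $\operatorname{ad}Y'$, and this map has non-zero complex trace.

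In particular $\mathfrak{k}'\subset\mathfrak{su}(3)$ fixes the non-zero vector $Y'$. So $\mathfrak{k}'\subset\mathfrak{su}(2)$, and $\dim\mathfrak{g}'$ is 6, 7 or 9. No semisimple algebra has dimension 7. In dimension 9 we have $\mathfrak{g}'=3\,\mathfrak{su}(2)$, which does not contain $\mathbb{C}^2$ as a $\mathfrak{k}'$-module. So $G/K=\SU(2)^2$.

The left-invariant form $\frac12\omega^2=\Psi|_{G/K}$ is closed. It is the contraction of a volume form with the bivector $\omega^{-1}$, so closedness means that the bracket $\Lambda^2\mathfrak{g}'\to\mathfrak{g}'$ annihilates $\omega^{-1}$. Thus $\omega^{-1}\in\mathfrak{su}(2)\otimes\mathfrak{su}(2)$, and both ideals are Lagrangian. A skew-Hermitian map that preserves a Lagrangian subspace has complex trace zero. This is a contradiction.

So we may take $G$ semisimple. By \cite[Theorem 1]{Rei10a}, a homogeneous space of such a group with an invariant $\mathrm{G}_2$-structure is, up to covering, one of the following:
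\begin{itemize}
\item $N_n$ or $S^7$, with a transitive subgroup $\SU(3)$ or $\Sp(2)$;
\item the Berger space $\SO(5)/\SO(3)$;
\item $V^{5,2}$, $Q^{1,1,1}$ or $M^{1,1,0}$.
\end{itemize}
The Berger space is isotropy irreducible and is not a sphere, so it admits no singular orbit.

The last three spaces are circle bundles over Hermitian symmetric spaces, and the fibre is the only trivial summand of the isotropy representation (compare \cite{Rei10b}). Conjugation by the element inducing the geodesic symmetry of the base therefore preserves every invariant metric. It gives an isometry of $I\times G/H^0$ with differential $\diag(I_2,-I_6)$ at a fixed point. There $\Psi=\frac12\omega^2+\mathrm{Re}\,\Omega$ for an $\SU(4)$-structure adapted to the fixed plane, and the isometry changes the sign of $\Omega$. This produces a second parallel 4-form, so the holonomy is not Spin(7).
\end{proof}

\section{Spin(7)-metrics with principal orbit $N(k,l)$}

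\subsection{Invariant Spin(7)-structures}

Throughout, $(i,j,k)$ denotes a cyclic permutation of $(1,2,3)$. The isotropy representation of $N_n$ is $U_1\oplus U_2\oplus U_3\oplus\R$, where $U_i$ is the root plane of weight $n_j-n_k$. Let $(\sigma_1+\sigma_2+\sigma_3,\Omega)$ be the nearly K\"ahler structure of $F_3$, with $\sigma_i\in\Lambda^2U_i^*$. Let $\theta$ be the invariant connection form of $N_n\to F_3$, normalised so that
\[
d\sigma_i=\mathrm{Re}\,\Omega,\qquad d\,\mathrm{Im}\,\Omega=-4\sum\sigma_j\sigma_k,\qquad d\theta=2\sum n_i\sigma_i .
\]
For non-zero $a_1,a_2,a_3,f$ put $h=a_1a_2a_3f$ and
\begin{equation}\label{diag}
\varphi=f\sum a_i^2\sigma_i\wedge\theta-a_1a_2a_3\,\mathrm{Im}\,\Omega,\qquad
\psi=\sum a_j^2a_k^2\,\sigma_j\sigma_k+h\,\mathrm{Re}\,\Omega\wedge\theta .
\end{equation}
The associated metric is diagonal, with coefficients $a_i^2$ and $f^2$.

\begin{lemma}\label{extra}
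Every $\SU(3)\times\U(1)$-invariant coclosed $\mathrm{G}_2$-structure on $N_n$ has the form \eqref{diag}. If the $n_i$ are pairwise distinct, the same holds for every $\SU(3)$-invariant one.
\end{lemma}

\begin{proof}
A $T^2$-invariant structure is given by a multiple of $\theta$ and a $T^2$-invariant $\SU(3)$-structure on $\bigoplus U_i$. The three complex weights must sum to zero, so the Hermitian form is $\pm\sum a_i^2\sigma_i$. The equation $d\psi=0$ fixes the phase of the complex volume form up to sign.

Now let the $n_i$ be distinct, and let $E$ generate the $\U(1)$-action. The weights $n_j-n_k$ are non-zero with sum zero. So the $\U(1)_n$-invariant 3-forms on $\bigoplus U_i$ are spanned by $\mathrm{Re}\,\Omega$ and $\mathrm{Im}\,\Omega$. Hence $\mathcal{L}_E\psi=d(E\lrcorner\psi)$ is $\U(1)$-invariant. Since $\mathcal{L}_E$ is semisimple, $\mathcal{L}_E\psi=0$.
\end{proof}

The flow \eqref{flow} becomes the system of \cite{CGLP2,Rei11}:
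\begin{equation}\label{ode}
\frac{\dot a_i}{a_i}=\frac{a_j^2+a_k^2-a_i^2}{a_1a_2a_3}+n_i\frac{f}{a_i^2},\qquad
\frac{\dot f}{f}=-\sum n_i\frac{f}{a_i^2}.
\end{equation}
It implies $\dot h/h=\sum a_i^2/(a_1a_2a_3)$. At a singular orbit or a vertex $h\to0$, so $a_1a_2a_3>0$. After replacing $(\theta,n,f)$ by $(-\theta,-n,-f)$ if necessary, we assume that $a_i,f>0$.

\subsection{A monotone gradient system}

Number the indices so that $n_3$ is the largest, and put $\nu_i=n_i/n_3$ for $i=1,2$. Then $\nu_i\le1$ and $\nu_1+\nu_2=-1$. Set
\[
X_i=\frac{a_i^2}{a_3^2},\qquad Z=n_3\frac{a_1a_2f}{a_3^3},\qquad dt=\frac{a_1a_2}{a_3}\,ds .
\]
With a prime denoting $d/ds$ in this section, \eqref{ode} becomes
\begin{equation}\label{XZ}
X_i'=4X_i(1-X_i)-2Z(X_i-\nu_i),\qquad Z'=Z(5-3X_1-3X_2-4Z).
\end{equation}
The metric is recovered from
\begin{equation}\label{recover}
(\log a_3)'=X_1+X_2-1+Z,\quad (\log f)'=-Z\Big(1+\frac{\nu_1}{X_1}+\frac{\nu_2}{X_2}\Big),\quad t'=a_3\sqrt{X_1X_2}.
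\end{equation}
We work in the convex set
\[
\mathcal{W}=\{\max(0,\nu_i)<X_i<1\ (i=1,2),\ Z>0\}.
\]
If $\nu_i=1$, we instead restrict to the invariant plane $X_i=1$ and discard this variable. The point $P_{\mathrm{alc}}=(1,1,0)$ is a sink.

\begin{lemma}\label{fixed}
The system \eqref{XZ} has exactly one fixed point $P_c$ with $Z>0$, and $P_c\in\mathcal{W}$. The linearisation at $P_c$ has one positive and two negative eigenvalues.
\end{lemma}

\begin{proof}
Put $p=X_1+X_2$, $q=X_1-X_2$ and $d=\nu_1-\nu_2$. The fixed point equations are
\[
4Z=5-3p,\qquad 4q^2=(p-1)(5-p),\qquad (5p-3)q=(5-3p)d .
\]
So $1\le p<\frac53$ and $(p-1)(5-p)(5p-3)^2=4d^2(5-3p)^2$. On $[1,\frac53]$ the left side increases from zero, while the right side decreases to zero or vanishes identically. There is therefore exactly one solution. Since $4(p^2-q^2)=5p^2-6p+5>0$, both $X_i$ are positive. The equation $X_i'=0$ then places $X_i$ between $\nu_i$ and $1$.

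The Jacobian is
\[
J=\begin{pmatrix}-B_1&0&-2(X_1-\nu_1)\\0&-B_2&-2(X_2-\nu_2)\\-3Z&-3Z&-4Z\end{pmatrix},\qquad B_{1,2}=\frac{5p-3}{2}\pm4q .
\]
Its eigenvalues are real, because a diagonal change of basis makes it symmetric (after splitting off $X_i$ if $\nu_i=1$). Its trace is negative. As $qd\ge0$,
\[
\det J=Z\big((5p-3)(6-2p)+40q^2+24qd\big)>0 .
\]
This determines the signs. A discarded variable has the negative eigenvalue $-4-2Z$.
\end{proof}

\begin{lemma}\label{tri}
A trajectory in $\mathcal{W}$ does one of the following. It converges to $P_{\mathrm{alc}}$, and the metric is ALC. It converges to $P_c$, and the metric is AC. Or it crosses a face $X_i=0$ transversally, and the metric is forward incomplete.
\end{lemma}

\begin{proof}
The vector field points inwards at $X_i=1$ and at $X_i=\nu_i>0$. The plane $X_i=0$ is invariant if $\nu_i=0$. Also $Z>0$ is preserved, and $Z$ decreases when $Z\ge\frac54$. So a trajectory can leave only through $X_i=0$ with $\nu_i<0$, where $X_i'=2\nu_iZ<0$. By \eqref{recover} the metric then degenerates at finite $t$.

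Suppose the trajectory stays in $\mathcal{W}$. The function
\[
\Phi=\sum_i\int^{X_i}\frac{2x(1-x)}{x-\nu_i}\,dx+\frac{5Z-2Z^2}{3}-Z(X_1+X_2)
\]
satisfies $X_i'=2(X_i-\nu_i)\,\partial_{X_i}\Phi$ and $Z'=3Z\,\partial_Z\Phi$. It is smooth on $\overline{\mathcal{W}}$, except that it tends to $-\infty$ at a face $X_i=\nu_i\in(0,1)$. It increases strictly away from the finitely many fixed points, so the trajectory converges to a fixed point. The fixed points other than $P_c$ have $Z=0$ and $X_i\in\{0,1\}$. At each of them except $P_{\mathrm{alc}}$ we have $5-3X_1-3X_2\ge2$, so $Z$ cannot tend to zero there.

Both remaining limits are hyperbolic, so the convergence is exponential in $s$. By \eqref{recover}, $t$ grows exponentially in $s$. At $P_{\mathrm{alc}}$ we obtain $a_i/t=1+O(t^{-\epsilon})$ and $f=\ell+O(t^{-\epsilon})$ with $\ell>0$. At $P_c$ the functions $a_i/t$ and $f/t$ converge at a polynomial rate to the coefficients of the cone. Estimates for the derivatives follow by differentiating the equations.
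\end{proof}

Write $x\preceq\tilde x$ if $X_i\le\tilde X_i$ for $i=1,2$ and $Z\ge\tilde Z$.

\begin{lemma}\label{compare}
Let $x(s)$ and $\tilde x(s)$ be distinct solutions in $\mathcal{W}$ with $x(s_0)\preceq\tilde x(s_0)$. If $x$ converges to $P_c$, then $\tilde x$ converges to $P_{\mathrm{alc}}$. If $\tilde x$ converges to $P_c$, then $x$ leaves $\mathcal{W}$.
\end{lemma}

\begin{proof}
In the variables $(X_1,X_2,-Z)$ the off-diagonal entries of the Jacobian are non-negative on $\mathcal{W}$. By Kamke's theorem \cite[Chapter 3]{Smith}, the order is preserved as long as both solutions lie in $\mathcal{W}$. In view of Lemma \ref{tri}, it remains to show that they cannot both converge to $P_c$.

By the Perron--Frobenius theorem, the positive eigenvalue $\lambda_+$ of $J$ has left and right eigenvectors with positive entries in these variables. Let $\ell$ be the left one. If both solutions converged to $P_c$, the positive function $\ell(\tilde x-x)$ would tend to zero. But its logarithmic derivative would tend to $\lambda_+>0$.
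\end{proof}

\subsection{Local solutions around the singular orbit}

On $M_n$ we have $a_1\to0$ and $a_2/a_3\to1$ as $t\to0$, while $f$ stays bounded. So the trajectory emanates from the fixed point $(0,1,0)$, whose eigenvalues are $2,4,-4$.

By the Poincar\'e--Dulac theorem, the unstable manifold has an analytic parametrisation $F(\xi,\eta)$ in which $\xi'=2\xi$ and $\eta'=4\eta+c\xi^2$. We normalise it so that $X_1$ has no $\xi^2$ term. Substitution in \eqref{XZ} gives
\[
X_1=-\nu_1\xi+\eta+\dots,\qquad X_2=1-\tfrac{1-\nu_2}{3}\xi+\dots,\qquad Z=\xi+(2\nu_1-1)\xi^2+\dots
\]
and $c=-4\nu_1^2+2\nu_1+2\nu_1(2\nu_1-1)=0$. The curve $\xi=0$ is the invariant line $X_2=1$, $Z=0$. The coefficients of $\xi\eta$ in $X_2$ and $Z$ are $\frac{3}{20}(1-\nu_2)$ and $-\frac34$. If $\nu_1=0$, the curve $\eta=0$ lies in the plane $X_1=0$. If $\nu_2=1$, the whole unstable manifold lies in $X_2=1$.

Hence, up to a shift of $s$, the trajectories from $(0,1,0)$ with $X_1,Z>0$ are
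\[
x_\mu(s)=F(e^{2s},\mu e^{4s}),
\]
with $\mu$ in the range stated in Theorem \ref{thmB}. They start in $\mathcal{W}$. Let $\Psi_\mu$ be the corresponding structure with $a_3(0)=1$.

Reidegeld \cite[Theorems 6.1 and 7.1]{Rei11} proved that there is a smooth solution near the singular orbit for every value of $f(0)>0$ if $n_1=0$, and for every value of $\dddot f(0)$ if $n_1<0$. In the first case $\mu=f(0)^{-2}$. In the second, $\mu$ is a non-constant affine function of $\dddot f(0)$. So all $\Psi_\mu$ close smoothly. If $n_1<0$, the leading terms are $a_1\sim t$ and $f\sim t/|n_1|$.

\subsection{Proofs of Theorems \ref{thmB} and \ref{thmC}}

\begin{proof}[Proof of Theorem \ref{thmB}]
The expansion of $F$ shows that $\partial_\mu x_\mu\succeq0$ for very negative $s$, locally uniformly in $\mu$. So $x_\mu(s)\preceq x_{\tilde\mu}(s)$ for $\mu<\tilde\mu$ and very negative $s$.

The set of ALC parameters is open because $P_{\mathrm{alc}}$ is a sink. The set of incomplete parameters is open by transversality. We show that both are non-empty. Fix a small $\epsilon>0$.

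As $\mu\to+\infty$, the trajectory passes arbitrarily close to $F(0,\epsilon)$. This point flows to $P_{\mathrm{alc}}$ along the line $X_2=1$, $Z=0$. So large $\mu$ are ALC.

If $n_1<0$ and $\mu\to-\infty$, the trajectory passes arbitrarily close to $F(0,-\epsilon)$, where $X_1<0$. So it has left $\mathcal{W}$. If $n_1=0$ and $\mu\to0$, it approaches the trajectory $x_0$ in the plane $X_1=0$. This plane contains no fixed point with $Z>0$. The proof of Lemma \ref{tri} then shows that $x_0$ crosses $X_2=0$ transversally, and so does $x_\mu$ for small $\mu$.

The parameter interval is connected, so some $\mu_\ac$ lies in neither set. It is AC by Lemma \ref{tri}, and Lemma \ref{compare} determines all other parameters. The last assertion is Lemma \ref{extra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
The cone is the fixed point $P_c$ for a suitable sign and ordering of $n$. By \eqref{recover}, the solutions asymptotic to it at the vertex are those on its unstable manifold. This manifold is a curve tangent to the positive eigenvector. So near $P_c$ one branch is $\succeq P_c$ and the other is $\preceq P_c$. Compare both with the constant solution using Lemma \ref{compare}.
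\end{proof}

\section{Spin(7)-metrics with principal orbit $N(1,1)$ or $S^7$}

\subsection{The full ODE system}

Both spaces are 3-Sasakian and fibre over $\CP2$ and $S^4$ respectively. They carry invariant vertical 1-forms $\eta_i$ and horizontal 2-forms $\omega_i$ with
\[
d\eta_i=\omega_i-2\eta_i^*,\qquad d\omega_i=2(\eta_k\omega_j-\eta_j\omega_k),\qquad \omega_a\omega_b=2\delta_{ab}\vol_4,
\]
where $\eta_i^*=\eta_j\eta_k$. On $N(1,1)$ there is one more invariant horizontal 2-form, the K\"ahler form $\kappa$ of $\CP2$. It satisfies $d\kappa=0$, $\kappa\omega_i=0$ and $\kappa^2=-2\vol_4$. For $n=(1,1,-2)$ the notation of the previous section is related to this one by
\begin{equation}\label{dict}
\eta_1=\tfrac12\theta,\quad \eta_1^*=\sigma_3,\quad \omega_1=\sigma_1+\sigma_2,\quad \kappa=\sigma_1-\sigma_2,\quad \Omega=-i(\eta_2+i\eta_3)(\omega_2-i\omega_3).
\end{equation}

Consider any invariant $\mathrm{G}_2$-structure. An element of $H^0$ acts as $1$ on the vertical and as $-1$ on the horizontal space, so the vertical space is associative. Hence
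\[
\varphi=e^{123}+\sum e^i\Omega_i,\qquad \psi=\alpha\vol_4+\sum e^je^k\Omega_i .
\]
Here $(e^i)=E(\eta_i)$ is an orthonormal vertical coframe, and the $\Omega_i$ are invariant horizontal 2-forms with $\Omega_a\Omega_b=2\alpha\delta_{ab}\vol_4$. The wedge product on such forms has signature $(3,1)$ or $(3,0)$, so $\alpha>0$. The $\Omega_i$ are oriented like the $\omega_i$. In vector notation this gives
\[
\psi=\alpha\vol_4+\eta^*\cdot(S\omega+v\kappa),\qquad \det S>0,\quad v\in\R^3,
\]
with $v=0$ on $S^7$. The structure equations show that $d\psi=0$ if and only if $S$ is symmetric. So $S$ is positive definite or has signature $(+,-,-)$.

Put $D=\det E$ and $\eps=\operatorname{sign}D$, and define
\begin{gather*}
\Gamma=S^2-vv^T,\qquad R=S^{-1},\qquad u=Rv,\qquad \gamma=(1-|u|^2)^{-1},\\
w=\Gamma^{-1}v=\gamma Ru,\qquad A=\Gamma^{-1}S=R+wu^T,\qquad \lambda=\tfrac{1}{2\alpha}+\tr A .
\end{gather*}
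From $S\omega+v\kappa=DE^{-1}(\Omega_i)$ we find that $\Gamma>0$, so that $|u|<1$, and
\begin{equation}\label{metric}
\Gamma=\alpha D^2g_{\mathrm{vert}}^{-1},\qquad V=\alpha|D|=(\alpha\det\Gamma)^{1/4},\qquad
\varphi=D\big(\eta_{123}+\alpha\,\eta\cdot(A\omega+w\kappa)\big).
\end{equation}
The eigenvalues of $A$ are real and have the same signs as those of $S$. On $N(1,1)$ the horizontal metric is Hermitian with fundamental form
\begin{equation}\label{herm}
\sqrt{\alpha\gamma}\,(\kappa+u\cdot\omega),
\end{equation}
since this form is orthogonal to the $\Omega_i$ and has square $-2\alpha\vol_4$.

We have $d\eta_{123}=\eta^*\cdot\omega$, $d(\eta_a\kappa)=-2\eta_a^*\kappa$ and
\[
d(\eta_a\omega_b)=2\delta_{ab}(\vol_4+\eta^*\cdot\omega)-2\eta_a^*\omega_b-2\eta_b^*\omega_a .
\]
From now on a prime denotes $\frac{1}{2V}\frac{d}{dt}$. The flow \eqref{flow} is
\begin{equation}\label{sys}
\eps S'=\lambda I-A-A^T,\qquad \eps v'=-w,\qquad \eps\alpha'=\tr A .
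\end{equation}

This system is equivariant under $\mathrm{O}(3)$, and $\SO(3)$ acts through the normaliser of $H^0$. Consequently, if a vector $e$ is at one time an eigenvector of $S$ with $v\perp e$ or $v\parallel e$, this holds at all times. If $S=\diag(s_1,s_2,s_3)$ and $v\parallel\e_k$, then
\begin{equation}\label{pm}
\eps(s_i-s_j)'=\frac{2(s_i-s_j)}{s_is_j},\qquad \eps(s_i+s_j)'=\frac1\alpha+2A_{kk}.
\end{equation}
Solutions with $v\parallel\e_1$ and $s_2=s_3$ have an additional circle symmetry. By \eqref{dict} they are the solutions of \eqref{ode} for $n=\pm(1,1,-2)$. For $n=(1,1,-2)$ we have $\alpha=a_1^2a_2^2$ and $s_2=2h$, and $v=0$ means $a_1=a_2$.

\begin{lemma}\label{ident}
Every solution of \eqref{sys} satisfies
\begin{align}
\eps u'&=R^2u-\big(\tfrac{1}{2\alpha}+\tr R\big)Ru,\qquad \eps(u\cdot v)'=-\lambda|u|^2,\label{u}\\
\eps\Gamma'&=2\lambda S-4I-2\gamma uu^T,\label{Gam}\\
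\eps(\log V^2)'&=\tfrac1\alpha\tr A+(\tr A)^2-\tr A^2-\tr\Gamma^{-1}.\label{V}
\end{align}
Moreover, $\sqrt{\alpha\gamma}\,\det(u,v,Sv)$ is constant.
\end{lemma}

\begin{proof}
For \eqref{u}, use $u'=R(v'-S'u)$ and $\lambda=\frac1{2\alpha}+\tr R+u\cdot w$. For \eqref{Gam}, use $AS=I+wv^T$ and $SA=I+\gamma uu^T$. The latter identity also gives $\tr A^2=\tr\Gamma^{-1}+\gamma\,u\cdot\Gamma^{-1}u$, and \eqref{V} follows.

Suppose $\delta=\det(u,v,Sv)\ne0$. Let $c_1,c_2,c_3$ be the elementary symmetric functions of $R$. By Cayley--Hamilton, $c_3S=R^2-c_1R+c_2I$, and so $Ru=c_1u-c_2v+c_3Sv$. We have
\begin{gather*}
\eps u'=-c_2u+c_3v-\tfrac1{2\alpha}Ru,\qquad \eps v'=-\gamma Ru,\\
\eps(Sv)'\equiv-\gamma(u\cdot v)Ru \pmod{u,v}.
\end{gather*}
Adding the diagonal coefficients in the basis $u,v,Sv$ gives
\[
\eps\frac{\delta'}{\delta}=-\frac{c_1}{2\alpha}+(\gamma-1)c_2-\gamma c_3\,u\cdot Su=-\frac{c_1}{2\alpha}-\gamma\,u\cdot(R^2-c_1R)u .
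\]
By \eqref{u}, $\eps(\log\sqrt\gamma)'=\gamma\,u\cdot(R^2-c_1R)u-\frac{\gamma}{2\alpha}u\cdot Ru$. The sum of these two expressions is $-\frac{1}{2\alpha}\tr A=-\eps(\log\sqrt\alpha)'$.
\end{proof}

Suppose that $v\perp e$ and $Se=se$. A hat denotes restriction or projection to $e^\perp$. Put $q=\frac1{2\alpha}+\frac1s$. Cayley--Hamilton on $e^\perp$ gives
\[
Ru=(\tr\hat R)u-(\det\hat R)v,\qquad \eps u'=-(\det\hat R)u-qRu .
\]
Therefore
\begin{equation}\label{cross}
\eps(u\times v)'=\big((\gamma-1)\det\hat R-q\tr\hat R\big)\,u\times v,\qquad
\eps\big(\log\gamma|u\times v|^2\big)'=-2q\tr\hat A,
\end{equation}
the second formula holding when $u\times v\ne0$.

\begin{lemma}\label{cones}
Every conical solution has $v=0$. Either $\eps=1$ and $S=\frac25\alpha I$, or $\eps=-1$ and $S$ is conjugate to $2\alpha\diag(1,-1,-1)$. In particular $\mathcal{C}$ is compact.
\end{lemma}

The second cone is the 3-Sasakian one. On $S^7$ it is flat.

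\begin{proof}
On a cone, $\eps(S,v,\alpha)'=b\,(S,v,\alpha)$ with $\eps b>0$. Suppose $v\ne0$. Then $u'=0$, so by \eqref{u} the vector $u$ is an eigenvector of $R$, and the other two eigenvalues satisfy $r_2+r_3=-\frac1{2\alpha}$. Let $a$ be the eigenvalue of $A$ on $u$. Then \eqref{sys} gives
\[
\lambda=a,\qquad b\alpha=a-\tfrac1{2\alpha},\qquad 2r_j^2-ar_j+b=0,\qquad a^2=-\gamma b>|b| .
\]
If $r_2\ne r_3$, then $(a\alpha,b\alpha^2)=(-1,-\frac32)$. If $r_2=r_3$, then $(a\alpha,b\alpha^2)=(\frac3{10},-\frac15)$. Both contradict $a^2>|b|$.

So $v=0$, $b\alpha=\tr R$, and the eigenvalues of $S$ solve $bs^2-\lambda s+2=0$. If they coincide, we get $s=\frac25\alpha$. Otherwise let $s$ be the simple and $\bar s$ the double eigenvalue. Then $bs\bar s=2$ and $\lambda=b(s+\bar s)$. Hence $\alpha=s+\frac12\bar s$ and $\frac1{2\alpha}=\lambda-b\alpha=\frac1s$. This gives $s=2\alpha=-\bar s$.
\end{proof}

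\subsection{Measuring the failure of the K\"ahler condition}

Call a solution \emph{indefinite} if $\eps=-1$ and $S$ has signature $(+,-,-)$. An \emph{axis} of such a solution is a unit eigenvector $e$ of $S$ with negative eigenvalue such that $v\perp e$ or $v\parallel e$. Then $A$ preserves $e^\perp$, we have $Ae=-me$ with $m>0$, and $\det\hat A<0$. Define
\[
y=2\alpha-\frac1m,\qquad z=\tr\hat A^{-1},\qquad P=m-\frac1{2\alpha}=\frac{m}{2\alpha}\,y,\qquad Q=-\tr\hat A=|\det\hat A|\,z .
\]
Note that $\lambda=-(P+Q)$ and $A^{-1}=S-uv^T$. Write $u_e=u\cdot e$ and $\Gamma_e=e\cdot\Gamma e$. One of $u_e$ and $\hat u$ vanishes, so \eqref{sys} and \eqref{u} give
\begin{equation}\label{yz}
y'=(1+u_e^2)P+(3+u_e^2)Q,\qquad z'=(2+|\hat u|^2)P+|\hat u|^2Q .
\end{equation}
Using $e\cdot Se=-m\Gamma_e$ and $1+\gamma u_e^2=m^2\Gamma_e$, equations \eqref{sys}, \eqref{Gam} and \eqref{V} become
\begin{gather}
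\alpha'=m+Q,\qquad (\log\Gamma_e)'=\frac m\alpha-2mQ+\frac{2}{\Gamma_e},\label{aG}\\
(\log V^2)'+2PQ=\frac m\alpha+2|\det\hat A|+\tr\Gamma^{-1}.\label{key}
\end{gather}

\begin{lemma}\label{sign}
The conditions $y,z>0$ and $y,z<0$ are each preserved forward. If $(y,z)\to0$ as $t\to0$, then either $y\equiv z\equiv0$ or $yz>0$ for all $t>0$.
\end{lemma}

\begin{proof}
The system \eqref{yz} is linear in $(y,z)$. Its coefficients are non-negative, and the off-diagonal ones are positive. This gives the first claim. It also shows that a non-zero solution with $yz\le0$ at $t_1$ has $yz<0$ on $(0,t_1)$, say $y>0>z$. On this interval
\[
(y-z)'=-bP+(4-b)Q<0,\qquad b=1+|\hat u|^2-u_e^2\in(0,2).
\]
So the positive function $y-z$ cannot tend to zero as $t\to0$.
\end{proof}

\begin{lemma}\label{kahler}
For any solution of \eqref{sys}, if $\omega_X$ is closed for an invariant unit field $X$, then $-\frac1{2\alpha}$ is an eigenvalue of $A$ at all times. If an indefinite solution has an axis with $y\equiv z\equiv0$, then such an $X$ exists.
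\end{lemma}

\begin{proof}
An invariant field $X$ is vertical, with components $\xi\in\R^3$, and
\[
X\lrcorner\varphi=D\big(\xi\cdot\eta^*+\alpha\,\xi\cdot(A\omega+w\kappa)\big).
\]
The closed invariant 2-forms are spanned by the $d\eta_i$ and $\kappa$. So $X\lrcorner\varphi$ is closed on an orbit exactly when $A^T\xi=-\frac{1}{2\alpha}\xi$.

Now let $y\equiv z\equiv0$. Take $\xi=e/a$, where $a^2=g_{\mathrm{vert}}(e,e)=\alpha D^2/\Gamma_e$. Put $\rho=\frac12\sqrt{\Gamma_e/\alpha}$. Then
\[
\omega_X=a\,dt\wedge(e\cdot\eta)+\rho\,d(e\cdot\eta)-\frac{v\cdot e}{2\rho}\,\kappa .
\]
By \eqref{aG}, $\rho'=\rho/\Gamma_e$, which says $\dot\rho=a$. Also $(v\cdot e)'=(v\cdot e)/\Gamma_e$, so the coefficient of $\kappa$ is constant. Hence $\omega_X$ is closed.
\end{proof}

\subsection{Forward complete solutions}

Along a forward complete solution, Lemma \ref{growth}, \eqref{metric} and \eqref{herm} show that $V$, $\alpha^{\pm1}$, $\Gamma^{\pm1}$, $\gamma$, $S$ and $v$ are polynomially bounded in $t$. We use this as follows. Suppose that $0\le\mathcal{R}\le(\log F)'$ with $F$ positive and polynomially bounded. Then $\int^tV\mathcal{R}\,dt\le C\log t$, and so
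\begin{equation}\label{good}
\mathcal{R}\le\frac{C}{tV}\quad\text{along some sequence }t_j\to\infty .
\end{equation}

\begin{proposition}\label{main}
Consider a forward complete indefinite solution with an axis $e$ for which $yz>0$. If $v$ is an eigenvector of $S$ with negative eigenvalue, assume that $e\parallel v$. Then $y,z>0$, and $v$ is zero or an eigenvector of $S$ with positive eigenvalue.
\end{proposition}

\begin{proof}
Suppose not. We first show that $2PQ\le(\log F)'$ for some polynomially bounded $F>0$. There are three cases.

If $y,z<0$, then $|P|<\frac1{2\alpha}$, and \eqref{aG} gives
\[
2PQ\le\frac{|Q|}{\alpha}=\frac m\alpha-(\log\alpha)'\le\Big(\log\frac{\Gamma_e}{\alpha}\Big)' .
\]
If $y,z>0$ and $0\ne v\parallel e$, then $P<m$ and $(\log|v|)'=1/\Gamma_e$. So
\[
2PQ\le2mQ=\frac m\alpha+\frac2{\Gamma_e}-(\log\Gamma_e)'\le\Big(\log\frac{\alpha|v|^2}{\Gamma_e}\Big)' .
\]
In the remaining case $v\perp e$ and $u\times v\ne0$. Then \eqref{cross} gives $2PQ=(\log\gamma|u\times v|^2)'$.

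By \eqref{key}, the estimate \eqref{good} applies to $\mathcal{R}=\frac m\alpha+2|\det\hat A|+\tr\Gamma^{-1}$. Also $m|\det\hat A|=\det A=\sqrt{\gamma/\det\Gamma}$. So at the times $t_j$ we have
\begin{equation}\label{bounds}
\Gamma\ge c\,tV\,I,\qquad \frac{\sqrt\gamma}{\alpha\sqrt{\det\Gamma}}\le\frac{C}{(tV)^2}.
\end{equation}
Multiplying the second inequality by $(\det\Gamma)^{-1/2}\le C(tV)^{-3/2}$ gives $\sqrt\gamma\,V^{-4}\le C(tV)^{-7/2}$. That is,
\[
1\le\gamma\le CV/t^7 .
\]
Since $V\le Ct^7$, the function $\gamma$ is bounded and $V\asymp t^7$ at these times. Now \eqref{bounds} gives $\Gamma\ge ct^8I$ and $\det\Gamma\le Ct^{24}$. Hence $\Gamma\asymp t^8I$ and $\alpha\asymp t^4$. As $S^2\le\gamma\Gamma$, the forms $t_j^{-4}\psi_{t_j}$ lie in a compact subset of $\mathcal{S}$.

By Lemmas \ref{conv} and \ref{cones}, the solution approaches the set of 3-Sasakian cones. Thus
\[
u\to0,\qquad 2\alpha m\to1,\qquad 4\alpha^2|\det\hat A|\to1,\qquad \frac y\alpha,\ \frac z\alpha\to0 .
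\]
By \eqref{yz}, $(y+z)'=(3+|u|^2)(P+Q)$. Since $y$ and $z$ have the same sign,
\[
(\log|y+z|)'=\frac{3+o(1)}{4\alpha^2},\qquad(\log\alpha)'=\frac{2+o(1)}{4\alpha^2}.
\]
So $|y+z|/\alpha$ is eventually increasing, although it tends to zero. This is a contradiction.
\end{proof}

\begin{proposition}\label{definite}
If a forward complete solution has $\eps=1$, $v=0$ and $S>0$, then $S$ has a repeated eigenvalue.
\end{proposition}

\begin{proof}
Suppose $s_1>s_2>s_3$. We have
\begin{gather*}
(\log\alpha)'\ge\frac1{\alpha s_3},\qquad (\log(s_2-s_3))'=\frac2{s_2s_3},\\
(\log s_3)'\le\frac1{2\alpha s_3}+\frac2{s_2s_3}-\frac1{s_3^2}.
\end{gather*}
Hence \eqref{good} applies to $\mathcal{R}=\frac1{s_3^2}+\frac1{\alpha s_3}$ with $F=\alpha^2(s_2-s_3)/s_3$. At the times $t_j$ this gives $s_3^2\ge ctV$ and $\alpha s_3\ge ctV$. Therefore
\[
V^4=(\alpha s_3)\,s_3\,s_2^2\,s_1^2\ge c(tV)^{7/2}.
\]
Since $V\le Ct^7$, it follows that $\alpha$ and all $s_i$ are comparable to $t^4$. By Lemmas \ref{conv} and \ref{cones}, $S/\alpha\to\frac25I$. Then $\alpha^2(\log(s_2-s_3))'\to\frac{25}2$ and $\alpha^2(\log\alpha)'\to\frac{15}2$. This contradicts $(s_2-s_3)/\alpha\to0$.
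\end{proof}

\section{Proof of Theorem \ref{thmA}}

Let $G$ be as in Proposition \ref{reduction}. We go through the connected groups $K\supset H$ for which $K/H$ is a sphere. For $G=\Sp(2)$ these are $\Sp(1)\times\U(1)$, $\Sp(1)^2$ and $\Sp(2)$. For $G=\SU(3)$ the candidates are $T^2$, $\SU(2)$, $\SO(3)$ and $\U(2)$, since $G/H$ is not a sphere.

\subsection{Singular orbits of codimension two}

Here $K=T^2$ or $\Sp(1)\times\U(1)$. The weight of $W$ is non-zero, and it is minus the sum of the complex weights of the tangent space of $G/K$.

For $T^2$, a non-zero signed sum of the three positive roots is twice a root. So $M=K_{F_3}$ and $G/H=N(1,1)/\Z_2$. For $\Sp(1)\times\U(1)$ the weights are $\pm(1,1)$ and $\pm2$, so $W$ has weight $\pm4$. Thus $M=K_{\CP3}$ and $G/H=S^7/\Z_4$. In both cases $H$ contains an element that rotates $\R^3$ by $\pi$ about the collapsing direction $\e_1$. We may therefore assume that $S$ is diagonal and $v\parallel\e_1$.

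By \eqref{smooth} and \eqref{metric}, the functions $\alpha$, $\Gamma_{11}$ and $A_{11}$ have finite non-zero limits as $t\to0$, while $|s_2|$, $|s_3|$ and $V$ are comparable to $t$. The second equation in \eqref{pm} gives $s_2+s_3=O(t^2)$. Hence $s_2s_3<0$ and $s_1<0$. Since $|s_2-s_3|\to0$, the first equation in \eqref{pm} gives $\eps=-1$. So the solution is indefinite with axis $\e_1$, and $z=s_2+s_3\to0$.

Near $t=0$, the system \eqref{yz} reads
\[
\dot y=O(t)\,y+O(t^{-1})\,z,\qquad \dot z=4VP=O(t)\,y .
\]
If $y(0)=0$, integration gives $\sup_{(0,t)}|y|\le Ct^2\sup_{(0,t)}|y|$, and so $y\equiv z\equiv0$. This is excluded by Lemmas \ref{kahler} and \ref{hol}. If $y(0)\ne0$, then $z$ has the sign of $y$ for small $t$, and hence for all $t$. Proposition \ref{main} now shows that $v=0$ and $y(0)>0$, that is,
\begin{equation}\label{C8}
0<|s_1(0)|<2\alpha(0).
\end{equation}

These initial values determine the solution. Indeed, take $r=|s_2-s_3|$ as the independent variable, and put $\zeta=z/r$ and $\chi=r(1-\zeta^2)/8$. Then $\zeta(0)=0$ and
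\[
\frac{d\alpha}{dr}=\chi m+\frac\zeta2,\qquad \frac{ds_1}{dr}=\chi(P-2m)+\frac\zeta2,\qquad \frac{d(r\zeta)}{dr}=2\chi P .
\]
The corresponding integral equations for $(\alpha,s_1,\zeta)$ define a contraction for small $r$.

Condition \eqref{C8} says that the twistor fibres of the singular orbit are smaller, relative to the base, than for the K\"ahler--Einstein metric. For all such initial values, Bazaikin constructed a smooth complete ALC metric with holonomy Spin(7) (\cite{Baz07}, restated in \cite[Theorem 2(2)]{BM}). This is case 3.

\subsection{Aloff--Wallach spaces with distinct weights}\label{distinct}

Let $G=\SU(3)$ and $\dim W\ge3$, and let the $n_i$ be distinct. By Lemma \ref{extra} the metric is diagonal. The kernel $\mathfrak{k}/\mathfrak{h}$ of its limit at $t=0$ is therefore a sum of some of the four standard summands. After renumbering, $\mathfrak{k}=\mathfrak{h}\oplus U_1$ or $\mathfrak{k}=\mathfrak{t}\oplus U_1$, where $\mathfrak{t}$ is the Lie algebra of $T^2$.

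In the first case $n_1=0$ and $M=M_{S^5}$. In the second, $K/H=S^3$ forces $H=H^0$ and $|n_1|=1$. The functions $f/t$ and $a_1/t$ have positive limits, and $\dot f\to-n_1\lim(f/a_1)^2$. So $n_1=-1$, and $n=(-1,-k,k+1)$ with $k\ge0$. Theorem \ref{thmB} gives case 4, and case 5 for $k\ne1$.

\subsection{The manifold $T^*\CP2$}

Let $H^0=\U(1)_{(1,1,-2)}$ and $\dim W\ge3$. This circle lies in no subgroup $\SU(2)$ or $\SO(3)$. So $K\cong\U(2)$, and $H=H^0$ is not central in $K$. After conjugation, $\mathfrak{k}=\mathfrak{t}\oplus U_2$.

By \eqref{smooth}, the metric is asymptotic as $t\to0$ to the diagonal one with $a_2=|f|=t$ and $a_1=a_3=a$ constant. Also $\psi_t$ tends to a multiple, possibly zero, of $\sigma_1\sigma_3$. With \eqref{dict} and \eqref{herm} we obtain, for some $c\in\R$,
\begin{gather*}
g_{\mathrm{vert}}\sim\diag(4t^2,a^2,a^2),\qquad \alpha\sim a^2t^2,\qquad \sqrt{\alpha\gamma}\to\tfrac12a^2,\\
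u\to\e_1,\qquad v\to c\,\e_1,\qquad S\to c\,\e_1\e_1^T .
\end{gather*}
In particular $v\ne0$ and $A^{-1}=S-uv^T\to0$.

The first integral of Lemma \ref{ident} tends to zero as $t\to0$, so it vanishes. Thus $u$ is not a cyclic vector for $S$, and $S$ has a unit eigenvector $e_0$ orthogonal to $u$ and $v$. This holds at all times with the same $e_0$, so $e_0\perp\e_1$. By \eqref{metric} its eigenvalue $s$ satisfies
\[
s^2=\alpha\det\big(g_{\mathrm{vert}}|_{e_0^\perp}\big)\sim4\alpha^2 .
\]
By \eqref{sys}, $\eps(s-\alpha)'=\frac1{2\alpha}-\frac2s$. For either sign of $s$, the right side has the opposite sign to $s-\alpha$ when $t$ is small. As $s-\alpha\to0$, this forces $\eps=-1$. Since $\alpha'=-\tr A$ and $\alpha\to0$, the matrix $S$ is not positive definite. So the solution is indefinite.

If $s>0$, then $S$ is negative definite on $e_0^\perp$, and \eqref{cross} shows that $|u\times v|$ is non-increasing. It tends to zero as $t\to0$, so $v$ is an eigenvector with negative eigenvalue.

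We can therefore choose an axis as Proposition \ref{main} requires. Take $e\parallel v$ if $v$ is an eigenvector with negative eigenvalue, and $e=e_0$ otherwise. Since $\alpha\to0$ and $A^{-1}\to0$, we have $(y,z)\to0$. The holonomy is Spin(7), so Lemmas \ref{sign}, \ref{kahler} and \ref{hol} give $yz>0$. By Proposition \ref{main}, $v$ is an eigenvector with positive eigenvalue, necessarily along $\e_1$.

The other eigenvalues $s_2,s_3$ are negative and tend to zero as $t\to0$. By \eqref{pm}, $|s_2-s_3|$ is non-increasing, so $s_2\equiv s_3$. Thus the structure is $\SU(3)\times\U(1)$-invariant. As in Section \ref{distinct}, it is some $\Psi_\mu$ with $n=(-1,-1,2)$. The unique AC member of this family is Calabi's hyperk\"ahler metric \cite{Cal}, see \cite{Chi22}. This gives case 5 for $k=1$.

\subsection{The manifolds $\mathbf{S}_+(S^4)$ and $\R^8$}

Here $G=\Sp(2)$, so $v=0$ and we may take $S$ diagonal.

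Let $K=\Sp(1)^2$. As $t\to0$, we have $s_i\to0$ and $|s_i/s_j|\to1$, while $\alpha$ has a positive limit. If $s_1>0>s_2,s_3$, then \eqref{pm} gives $(s_1+s_2)'/(s_1-s_2)'\to\frac12$. By l'H\^opital's rule this contradicts $(s_1+s_2)/(s_1-s_2)\to0$. So $S>0$, and \eqref{pm} gives $\eps=1$.

By Proposition \ref{definite} two eigenvalues coincide. The solution is therefore the solution $\Psi_\mu$ of \eqref{ode} for $n=(-2,1,1)$, placed on $\mathbf{S}_+(S^4)$. This is the $\mathbb{B}_8$ family, which is smooth along $S^4$ \cite{CGLP1,Baz08}. By Theorem \ref{thmB} its complete members are ALC, except for one AC member, which must be the Bryant--Salamon metric. This is case 2.

Let $K=\Sp(2)$. As $t\to0$, the form $t^{-4}\psi_t$ converges to the link of the flat cone. By Lemma \ref{cones} the solution is indefinite. Its two negative eigenvalues tend to zero, so they coincide by \eqref{pm}. It therefore solves \eqref{ode} for $n=(-1,-1,2)$ and emanates from $P_c$. By the proof of Theorem \ref{thmC}, there is up to scale only one such solution that is forward complete and not flat. It must be the $\mathbb{A}_8$ metric. This is case 1.

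\subsection{The holonomy of the listed metrics}

It remains to check that all listed metrics have holonomy Spin(7). Case 3 was quoted above. For the others we use Lemma \ref{hol}.

If the $n_i$ are distinct, the only invariant unit vector fields have $X\lrcorner\varphi=\pm\sum a_i^2\sigma_i$, which is not closed. In case 2 all eigenvalues of $A$ are positive, so Lemma \ref{kahler} applies. For the ALC metrics on $\R^8$ and $T^*\CP2$, one eigenvalue of $\alpha A$ is positive. The other two equal $\alpha/s_2$, which tends to $-\infty$ because $\alpha\asymp t^4$ and $|s_2|\asymp t^3$. So Lemma \ref{kahler} applies again. This completes the proof of Theorem \ref{thmA}. \qed

\end{document}
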